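\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\eps{\varepsilon}
\newcommand\cR{\mathcal{R}}
\newcommand\cV{\mathcal{V}}
\newcommand\cT{\mathcal{T}}
\newcommand\cA{\mathcal{A}}
\newcommand\bL{\mathbf{L}}
\newcommand\bT{\mathbf{T}}
\newcommand\bJ{\mathbf{J}}
\newcommand\bZ{\mathbf{Z}}
\newcommand\bv{\mathbf{v}}
\newcommand\bw{\mathbf{w}}
\newcommand\bx{\mathbf{x}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\dist}{dist}

\title[Euler blowup from analytic data]{Blowup of the velocity from real analytic data for the incompressible Euler equation on a compact manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

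\begin{document}

\begin{abstract}
We construct a compact real analytic Riemannian manifold $(M,g)$ without boundary, and a real analytic solution of the unforced Euler equations
\begin{align*}
\partial_t u+\nabla_u u&=-\grad_g p\\
\dv_g u&=0
\end{align*}
on $[0,T_*)\times M$, whose maximal speed is comparable to $(T_*-t)^{-1}$. The proof goes through universality, as proposed by Tao. We show that an algebraic forced flow with a positive energy budget becomes an Euler flow after adding dimensions modelled on a non-compact Lie group, and we then exhibit a collapsing vortex with such a budget.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the incompressible Euler equations
\begin{equation}\label{euler}
\partial_t u+\nabla_u u=-\grad_g p,\qquad \dv_g u=0
\end{equation}
for a velocity $u$ and a pressure $p$ on a compact Riemannian manifold $(M,g)$. Our compact Riemannian manifolds are always connected, orientable and without boundary, and \emph{analytic} means real analytic. Smooth data determine a unique smooth solution for a short time \cite{ebin}.

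In \cite{tao-2}, Tao conjectured that such a solution can break down in finite time for a suitable $(M,g)$. The route he suggested, following \cite{tao-ns}, was to choose the geometry so that the fluid can be programmed, and to program it to pass its motion on to ever smaller and faster scales. Much flexibility has been found in this direction \cite{tao-1,tao-2,tdl,cmp}, but these results do not produce singular solutions. On the other side, Buttsworth and Orchard \cite{bo} proved global regularity for flows of cohomogeneity one.

The conjecture has recently been settled by a different route. OpenAI \cite{openai} obtained blowup from smooth data on $\R^3$, and Alp\"oge, Buckmaster and Coiculescu \cite{abc} did so on the flat three-torus; see also \cite{swz}. These works develop the multiscale method of C\'ordoba and Mart\'inez-Zoroa \cite{cmz}. Earlier unforced examples had limited regularity \cite{elgindi} or used a boundary \cite{chenhou}. In the new constructions the datum contains infinitely many small localised wave packets, one for each scale, which the flow amplifies in turn. The datum is compactly supported in \cite{openai}. In \cite{abc} it lies in no Gevrey class, and the velocity stays bounded.

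This leaves two basic questions. Can a fluid with no force and no boundary become singular from analytic data, with no such packets planted in advance? And can the velocity itself, rather than its derivatives, become infinite? We are not aware of an earlier example of either phenomenon on a compact manifold. Our main result gives both.

\begin{theorem}[Main theorem]\label{main}
There exist a compact analytic Riemannian manifold $(M,g)$, a time $0<T_*<\infty$, and an analytic solution $(u,p)$ of \eqref{euler} on $[0,T_*)\times M$, such that
$$\|u(t)\|_{L^\infty(M)}\asymp (T_*-t)^{-1}.$$
More precisely, there is a non-empty compact analytic submanifold $S\subset M$, of some positive even codimension $2n$, such that
\begin{equation}\label{profile}
|u(t,\cdot)|_g\asymp \Big(T_*-t+\dist(\cdot,S)^{\frac1{2n+1}}\Big)^{-1}
\end{equation}
on $[0,T_*)\times M$. The solution continues analytically to a neighbourhood of $\{T_*\}\times(M\setminus S)$.
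\end{theorem}

Here $\asymp$ means that the ratio of the two sides lies between two positive constants. The dimension of $M$ is large and we do not compute it, and the metric is tailored to the solution. We make no claim about stability, about flat manifolds, or about the Navier--Stokes equations. The proof uses no earlier blowup theorem and no stability analysis. Apart from textbook material it relies only on two theorems, of Borel and of Schm\"udgen, which are stated where they are needed.

The manifold has the form $M=N\times(\Lambda\backslash G)\times S^1$, where $\Lambda$ is a cocompact lattice in a Lie group $G$. Seen from $N$, each particle carries a momentum $\mu\in\mathfrak g^*$, which evolves by a Hamiltonian ODE and exerts a force on the particle (Section \ref{internal}). For the compact groups used in \cite{tao-1,tao-2}, $\mu$ stays bounded. For non-compact $G$ it need not. A particle that has stored energy $K$ in $\mu$ can exert a force of size $K$ and vary it at the rate $\sqrt K$. Thus a particle with $K\asymp(T_*-t)^{-2}$ can keep pace with a blowup. In Section \ref{univ} we make this precise: under suitable scaling hypotheses, an algebraic force can be generated in this way if the energy left over for $\mu$ is algebraic and positive.

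That energy has to come from work done by the pressure. We therefore need a pressure of size $(T_*-t)^{-2}$ on a set of small volume, and we take this set to be the core of a slender vortex that is spun up by axial stretching (Section \ref{vortex}). The swirl is arranged in a pattern that travels along the axis, with the outer layers lagging behind. The resulting pressure gradient does more work on the core than the stretching costs (Lemma \ref{gain}). The energy obtained in this way need not be algebraic. We approximate it by an algebraic function at the price of a small energy flux, and then realise this flux exactly by fluctuations in two more dimensions (Section \ref{energy}). Section \ref{final} assembles the pieces.

Several devices are borrowed. The use of a Lie group as a fibre, and of an extra circle to normalise the volume, is from \cite{tao-1}. Lowering the degree of a polynomial ODE by adding variables was used for the Euler equations by Torres de Lizaur \cite{tdl}. Retaining only an energy balance, with an otherwise free force, recalls Scheffer's work \cite{scheffer}, and exchanging a flux for fluctuations recalls the subsolutions of \cite{dls}. An axially stretched vortex also appears in OpenAI's construction for the forced Navier--Stokes equations \cite{openai-ns}.

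\section{Fluids with internal variables}\label{internal}

We give the dual $\mathfrak g^*$ of a Lie algebra its Lie--Poisson bracket. The sign convention is immaterial, since our Hamiltonians are even.

\begin{proposition}\label{lift}
Let $N$ be a compact analytic Riemannian manifold, and let $G$ be a connected Lie group with a cocompact lattice $\Lambda$. Let $H:N\times\mathfrak g^*\to\R$ be analytic, and a positive definite quadratic form in its second argument. On some time interval, let $u_N$ be an analytic divergence-free velocity field on $N$, and let $p$ and $\mu$ be analytic time-dependent functions on $N$ with values in $\R$ and $\mathfrak g^*$. Suppose that along each trajectory $\gamma$ of $u_N$ we have
\begin{equation}\label{newton}
\nabla_{\dot\gamma}\dot\gamma=-\grad p-(\grad H)(\gamma,\mu),\qquad \dot\mu=\{\mu,H(\gamma,\cdot)\},
\end{equation}
where $\grad H$ is taken in the first argument. Then $M=N\times(\Lambda\backslash G)\times S^1$ has an analytic metric $g$ and an analytic solution $(u,p)$ of \eqref{euler} with
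$$\tfrac12|u|_g^2=\tfrac12|u_N|^2+H(\cdot,\mu).$$
\end{proposition}

\begin{proof}
Left-invariant vector fields descend to $\Lambda\backslash G$. They preserve its Haar volume, since a group with a lattice is unimodular. They also identify $T^*(\Lambda\backslash G)$ with $(\Lambda\backslash G)\times\mathfrak g^*$, and the projection to $\mathfrak g^*$ is a Poisson map. Let $g$ be the metric whose geodesic Hamiltonian, at a covector $(\xi,\mu,\xi_0)$ lying over $\bx\in N$, is
$$\mathcal H=\frac12|\xi|^2+H(\bx,\mu)+\frac{\xi_0^2}{2\det H(\bx,\cdot)}.$$
Its volume form is a constant multiple of the product volume form.

Let $u$ be the sum of $u_N$ and the left-invariant field $\partial_\mu H(\bx,\mu(t,\bx))\in\mathfrak g$. This field is divergence-free, and $u^\flat=(u_N^\flat,\mu,0)$. By \eqref{newton}, the lift by $u^\flat$ of any trajectory of $u$ obeys Hamilton's equations for $\mathcal H+p$. Every trajectory therefore has acceleration $-\grad_g p$, which is \eqref{euler}.
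\end{proof}

We now choose the group. Let $s_0=\log\frac{3+\sqrt5}2$. Fix a sufficiently large integer $n$, and a real number $\omega$ with
\begin{equation}\label{omega}
\omega\ge n,\qquad n\omega s_0\in\pi\Z.
\end{equation}
On $\R^5=\R\times\R\times\C\times\R$ consider the linear map
$$\Theta=\operatorname{diag}(1,\ 2n+1,\ 1-2in\omega,\ 0).$$
Take variables $z=(Q,P)\in\R^{2l}$, $q,q'\in\R^5$ and $m\in\R$, whose non-zero Poisson brackets are
\begin{equation}\label{brackets}
\{Q_i,P_i\}=1,\qquad \{q,m\}=\Theta q,\qquad \{q',m\}=-\Theta q'.
\end{equation}
The components of $\mu=(z\otimes z,q,q',m)$ span the Lie algebra $\mathfrak g$ of
$$G=\mathrm{Sp}(2l,\R)\times(\R\ltimes\R^{10}),$$
and $\mu$ is a Poisson map to $\mathfrak g^*$.

This group has a cocompact lattice. For the first factor we use Borel's theorem \cite{borel} that every connected semisimple Lie group has one. For the second, \eqref{omega} shows that $e^{s_0\Theta}\oplus e^{-s_0\Theta}$ is diagonal, with its entries occurring in pairs $e^{\pm js_0}$, $j\in\Z$. It is thus conjugate to a direct sum of powers of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and preserves a lattice in $\R^{10}$. We take the semidirect product of $s_0\Z$ with this lattice.

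\section{Universality of the internal dynamics}\label{univ}

By an \emph{algebraic manifold} we mean a compact subset $\Sigma$ of a Euclidean space that is the common zero set of finitely many polynomials whose differentials are linearly independent on $\Sigma$. Let $\cR$ be the ring of quotients of polynomials whose denominators do not vanish on $\Sigma$. For vector-valued functions, membership in $\cR$ is understood componentwise. We will use a special case of Schm\"udgen's theorem \cite[Corollary 3]{schmudgen}: a polynomial that is strictly positive on a compact real algebraic set agrees on that set with a sum of squares of polynomials. In particular, strictly positive elements of $\cR$ are sums of squares in $\cR$.

In the next statement, $\Sigma$ is the space of states of a particle and $r$ is its time scale. The particle has position $X$ and internal energy $K$, and needs to be given the force $F$.

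\begin{proposition}\label{realise}
Let $\Sigma$ be an algebraic manifold, and let $r\in\cR$ satisfy $dr\ne0$ wherever $r=0$. Let $D_t$ be a vector field on $\{r\neq0\}$ with $D_t\cR\subset r^{-1}\cR$ and $D_tr\in\cR$. Let
$$X\in\cR,\qquad K,F\in r^{-2}\cR,\qquad q,\beta\in r^{-1}\cR,$$
where $K$ is scalar, $X,F$ take values in $\R^J$, and $q,\beta$ take values in $\R^5$. Let $\lambda$ be a finite sum of one-forms $r^{-1}f\,dh$ and $r^{-2}f\,dr$ with $f,h\in\cR$. Assume the following.
\begin{itemize}
\item[(i)] $r^2K$ is strictly positive on $\Sigma$.
\item[(ii)] The last component of $q$ is $1$, $D_tq=-\frac{D_tr}r\Theta q$, and $\beta\cdot\Theta q=0$.
\item[(iii)] $dK+F\cdot dX+\iota_{D_t}d\lambda=\beta\cdot dq$.
\end{itemize}
Then for some $l$ there are an analytic map $z:\{r>0\}\to\R^{2l}$ and a polynomial $H$ on $\R^J\times\mathfrak g^*$ with the following properties. The function $H(X',\cdot)$ is a positive definite quadratic form whenever $|X'|\le2$, and with $\mu=(z\otimes z,q,0,0)$ we have
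\begin{equation}\label{goal}
H(X,\mu)=K,\qquad \partial_XH(X,\mu)=-F,\qquad D_t\mu=\{\mu,H(X,\cdot)\}
\end{equation}
on $\{r>0\}$.
\end{proposition}

\begin{proof}
\emph{Step 1: Clebsch variables.} The pair $(Q_i,P_i)=r^{-1/2}(h,f)$ has
$$P_i\,dQ_i=r^{-1}f\,dh-\tfrac12r^{-2}fh\,dr.$$
Using such pairs, some with $h=1$, we can write $\lambda=P\cdot dQ$ with $z=(Q,P)\in r^{-1/2}\cR$. Put $\alpha=(-D_tP,D_tQ)\in r^{-3/2}\cR$. Then (iii) becomes
\begin{equation}\label{first}
dK=\alpha\cdot dz+\beta\cdot dq-F\cdot dX.
\end{equation}
Denote by $\bar z,\bar\alpha,\bar q,\bar\beta,\bar K,\bar F$ the elements $r^{1/2}z$, $r^{3/2}\alpha$, $rq$, $r\beta$, $r^2K$, $r^2F$ of $\cR$. In terms of these, (iii) reads, on all of $\Sigma$,
$$r\,(d\bar K-\bar\alpha\cdot d\bar z-\bar\beta\cdot d\bar q+\bar F\cdot dX)=f\,dr,\qquad f\coloneqq2\bar K-\tfrac12\bar\alpha\cdot\bar z-\bar\beta\cdot\bar q.$$
Evaluating on the tangential gradient $\nabla r\in\cR$ gives $f|\nabla r|^2\in r\cR$. Since $|\nabla r|^2+r^2$ is invertible in $\cR$, it follows that $f\in r\cR$. Add $f/r$ to the last component of $\bar\beta$. This does not affect (ii) or (iii), and it makes $f$ vanish. We now have
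\begin{gather}
4\bar K=\bar\alpha\cdot\bar z+2\bar\beta\cdot\bar q,\label{eulerid}\\
d\bar K=\bar\alpha\cdot d\bar z+\bar\beta\cdot d\bar q-\bar F\cdot dX.\label{second}
\end{gather}

We may append to $z$ further pairs $(r^{-1/2}h,0)$ with $h\in\cR$, and extend $\alpha$ by the same formula, without disturbing these identities. We call such a pair a \emph{passenger}, and write $[h]$ for its $Q$-coordinate, regarded as an independent variable of $H$. The first passenger is $Q_0=[1]$.

By \eqref{brackets} and (ii), the equations \eqref{goal} will hold if along our map we have $H=K$ and
$$(\partial_X,\partial_z,\partial_q,\partial_{q'},\partial_m)H=(-F,\ \alpha,\ \beta,\ 0,\ -D_tr/r).$$
Give $z$ weight one, $q,q',m$ weight two, and $X$ weight zero. Then $H$ is to be homogeneous of weight four. It is therefore enough to arrange that, at the normalised points $(X,\bar z,\bar q,0,0)$, it has value $\bar K$ and gradient $(-\bar F,\bar\alpha,\bar\beta,0,-D_tr)$. These points have $Q_0=1$. By \eqref{eulerid} and Euler's identity, the $Q_0$ derivative is correct once the value and the other derivatives are. So we set $Q_0=1$ and homogenise at the end.

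\emph{Step 2: matching the gradient.} By (i) and Schm\"udgen's theorem,
$$\bar K=c+\sum_is_i^2+\frac{|\bar F|^2}{4C^2}$$
for some constants $c,C>0$ and some $s_i\in\cR$. Take as passengers the ambient coordinates of $\Sigma$, the functions $s_i,X,\bar F,\bar q,\bar\beta$, and the components of $\bar z,\bar\alpha$ belonging to the original pairs. Include also all intermediate results in a computation of these functions, and of the defining polynomials of $\Sigma$, from the ambient coordinates by affine combinations, products and reciprocals. Call this list $v$. It embeds $\Sigma$ as a submanifold cut out by polynomials $R_j$ of degree at most two with independent differentials: there is one relation for each step of the computation, and one for each defining polynomial.

With $z$ running over the original pairs only, put
\begin{align*}
H_1={}&c+\sum_i[s_i]^2+\Big|C(X-[X])-\frac{[\bar F]}{2C}\Big|^2\\
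&+[\bar\alpha]\cdot(z-[\bar z])+[\bar\beta]\cdot(q-[\bar q]).
\end{align*}
At the normalised points this has the required value and the required derivatives in $X,z,q$. By \eqref{second} and the chain rule, its differential in the variables $v$ annihilates the tangent space of $v(\Sigma)$. That differential therefore equals $-\sum_jc_j\,dR_j$, and inverting a Gram matrix shows that $c_j\in\cR$.

We next complete the list of passengers. For a common denominator $\Delta$, the algebra $\cR'$ generated by the ambient coordinates and $1/\Delta$ contains $v$, the $c_j$, $D_tr$, and the images of the ambient coordinates under $rD_t$. It is then stable under $rD_t$. Choose generators $h_1,h_2,\dots$ of $\cR'$, finite in number, that include $v$, the $c_j$ and $D_tr$. Schm\"udgen's theorem, applied to the graph of $1/\Delta$, shows that a large constant minus $\sum h_i^2$ is a sum of squares in $\cR'$. After adding generators we may thus assume that $\sum h_i^2$ is constant.

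Our final list of passengers consists of all ordered products $h_{i_1}\cdots h_{i_j}$ with $0\le j\le j_0$. It contains the earlier passengers, and the sum of the squares of its members is a constant $C_1$. For a passenger $Q_i=r^{-1/2}h$, the function $r^{3/2}D_tQ_i=rD_th-\frac12hD_tr$ has degree at most $j_0+O(1)$ in the generators. For large $j_0$ it is therefore given by a polynomial $\pi_i$ of degree at most two in the passengers. The polynomial
$$H_2=H_1+\sum_j[c_j]R_j-m[D_tr]+\sum_{\text{passengers}}P_i\pi_i$$
has the required value and gradient, because $R_j$, $m$ and the passenger momenta $P_i$ vanish at the normalised points.

\emph{Step 3: positivity.} Homogenise $H_2$ to weight four using $Q_0$, and let $\mathcal S\subset\mathfrak g^*$ be the span of the values of $\mu$ at the normalised points. The second and third terms of $H_1$ become sums of squares of linear forms in $\mu$. All later terms of $H_1$ and $H_2$ become sums of products of two linear forms, one of which vanishes on $\mathcal S$. For the first term $cQ_0^4$ we use the identity
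$$C_1^2Q_0^4=\sum_{i,j}(Q_iQ_j)^2-\Big(\sum_iQ_i^2+C_1Q_0^2\Big)\Big(\sum_iQ_i^2-C_1Q_0^2\Big),$$
where the sums run over the passengers. The last factor vanishes on $\mathcal S$. Each component of $\mu$ agrees on $\mathcal S$ with zero or with one of these $Q_iQ_j$, so the first sum is positive definite on $\mathcal S$.

We have now written $H_2$ as a quadratic form on $\mathfrak g^*$ which is positive definite on $\mathcal S$ for every value of $X$. Adding a large multiple of the squared distance to $\mathcal S$ makes it positive definite on $\mathfrak g^*$ for $|X|\le2$. This changes neither the value nor the gradient at the normalised points.
\end{proof}

\section{A slender vortex}\label{vortex}

The vortex has $2n$ transverse dimensions and a circular axis. We write $x\in[0,1]$ for the square of the radius, $y\in\R/2\pi\Z$ for the axial coordinate, and $\Gamma$ for the angular momentum. The volume element is $dV\,dy$ with $V=x^n$. Until Section \ref{final} we use as time a parameter $\eps\in[0,\eps_0]$ that decreases to zero at the singularity. Here $\eps_0\le1/100$ will be made smaller later. We want an incompressible flow that transports $\Gamma$, and a pressure $p_0$ that nearly obeys the centrifugal balance $\partial_xp_0=\Gamma^2/x^2$.

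We describe these in coordinates $\zeta\in[0,1]$ and $\eta\in\R/2\pi\Z$. Put
$$\kappa=\frac1n,\qquad k=1+\kappa,\qquad E=\eps+\zeta,\qquad w=\frac\zeta E.$$
The closure of our domain in the variables $(E,w,\eta)$ is the compact set
$$\Omega=\{E\ge0,\ 0\le w\le1,\ wE\le1,\ (1-w)E\le\eps_0\}\times\R/2\pi\Z.$$
Let $\cR_0$ be the ring of rational functions of $E,w,\cos\eta,\sin\eta$ whose denominators do not vanish on $\Omega$. The operators $E\partial_\eps$, $\zeta\partial_\zeta$ and $\partial_\eta$ preserve each space $E^s\cR_0$. The \emph{leading part} of $E^sf$, with $f\in\cR_0$, is $E^s(f|_{E=0})$. If it vanishes, then $E^sf\in E^{s+1}\cR_0$.

Define
\begin{gather*}
\sigma=\zeta(1-\zeta^3),\qquad V^0(\eps,\sigma)=\sigma^n(\eps+\sigma)^{n+1},\qquad V=V^0(\eps,\sigma)+\zeta^{2n+4},\\
x=V^{1/n},\qquad y=\eta+\omega\log E,\qquad \chi=\cos^2(\eta/2),\qquad \Gamma=\sigma\chi.
\end{gather*}
We claim that for large $n$,
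\begin{equation}\label{mono}
V_\zeta\ge V_\eps,\qquad \frac{V_\zeta}{\zeta^{n-1}E^{n+1}}\ \text{is a strictly positive element of }\cR_0.
\end{equation}
The quotient is a polynomial in $E,w$. We have
\begin{align*}
V^0_\sigma&=\sigma^{n-1}(\eps+\sigma)^n\big(n(\eps+\sigma)+(n+1)\sigma\big),\\
V_\eps&=(n+1)\sigma^n(\eps+\sigma)^n.
\end{align*}
If $\zeta^3\le1/12$, then $\sigma_\zeta\ge2/3$ and $\sigma\ge11\zeta/12$, and both claims follow. Otherwise $\eps+\sigma\le0.95\zeta$. In that case $|\sigma_\zeta V^0_\sigma|+V_\eps=O(n(0.95\zeta)^{2n})$, which is negligible compared with $(2n+4)\zeta^{2n+3}$. This proves \eqref{mono}.

We also have
\begin{equation}\label{xform}
x=\zeta E^k\nu^{1/n},\qquad \nu=(1-\zeta^3)^n(1-w\zeta^3)^{n+1}+w^{n+1}\zeta^3,
\end{equation}
where $\nu$ is strictly positive on $\Omega$ and $\nu-1\in E^3\cR_0$. In particular, for $\eps>0$ the map $\zeta\mapsto x$ is an analytic diffeomorphism of $[0,1]$.

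To define the pressure, introduce for $s>0$ the averages
$$\Xi_s(\eta)=s\int_0^\infty e^{-s\rho}\chi(\eta-\omega\rho)^2\,d\rho.$$
These are strictly positive trigonometric polynomials, with $s\Xi_s+\omega\Xi_s'=s\chi^2$. Since $\chi^2=\frac38+\frac12\cos\eta+\frac18\cos2\eta$, they satisfy
\begin{equation}\label{avg}
|\Xi_s-\tfrac38|\le s/\omega.
\end{equation}
At fixed $y$ we have $\partial_E(E^{-s}\Xi_s)=-sE^{-s-1}\chi^2$. Hence the function
$$p_0=-(2n+1)E^{-\kappa}\Xi_\kappa(\eta)+\eps E^{-k}\Xi_k(\eta)\in E^{-\kappa}\cR_0$$
has, at fixed $y$, the derivatives
\begin{equation}\label{pder}
\partial_\zeta p_0=(1+kw)\chi^2E^{-k},\qquad \partial_\eps p_0=\partial_\zeta p_0+E^{-k}\Xi_k.
\end{equation}
Its $\eps$-derivative at fixed $x$ and $y$ is therefore
\begin{equation}\label{psi}
\psi=E^{-k}\Big(\Xi_k+\Big(1-\frac{V_\eps}{V_\zeta}\Big)(1+kw)\chi^2\Big).
\end{equation}
By \eqref{mono}, $E^k\psi$ is a strictly positive element of $\cR_0$.

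It remains to define the flow. From now on partial derivatives refer to the coordinates $(\eps,\zeta,\eta)$ unless stated otherwise, and $\dv$ is the divergence in $(\zeta,\eta)$ with respect to $dV\,dy=V_\zeta\,d\zeta\,d\eta$. Let $W=\tan(\eta/2)$, so that $\sigma=\Gamma(1+W^2)$, and set
\begin{gather*}
Y=2\int_2^WV^0_\sigma\big(\eps,\Gamma(1+s^2)\big)\,ds,\qquad \bT=\frac{\Gamma_\zeta\partial_\eta-\Gamma_\eta\partial_\zeta}{V_\zeta},\\
\bL=Y\bT,\qquad \bv=-Y_\eps\bT,\qquad D=\partial_\eps+\bv.
\end{gather*}
We have $\dv\bT=0$, $\bT\Gamma=0$ and $\bT W=\sigma_\zeta/(2V_\zeta)$. Consequently
\begin{equation}\label{incomp}
D\Gamma=0,\qquad \dv\bv=-V_{\zeta\eps}/V_\zeta.
\end{equation}
The second identity says that $D$ preserves $V_\zeta\,d\eps\,d\zeta\,d\eta$.

These fields are regular at $\eta=\pi$. Indeed, the substitution $s=2+\rho(W-2)$ gives
\begin{equation}\label{Yform}
\begin{gathered}
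Y=2(W-2)\int_0^1V^0_\sigma(\eps,\sigma j_\rho)\,d\rho,\\
j_\rho=\cos^2\tfrac\eta2+\big(2(1-\rho)\cos\tfrac\eta2+\rho\sin\tfrac\eta2\big)^2.
\end{gathered}
\end{equation}
The functions $j_\rho$, $W\chi$ and $W\chi'$ are trigonometric polynomials in $\eta$, and $j_\rho>0$ for $\rho>0$. The integral is a homogeneous polynomial of degree $2n$ in $(\eps,\sigma)$, divisible by $\sigma^{n-1}$. Let $\cV$ be the space of $\cR_0$-linear combinations of $\zeta(1-\zeta)\partial_\zeta$ and $\partial_\eta$ that annihilate $\Gamma$. From \eqref{mono} and \eqref{Yform} we obtain
\begin{equation}\label{classes}
\begin{gathered}
\bL\in\cV,\qquad \bv\in E^{-1}\cV,\\
\dv(E^s\cV)\subset E^s\cR_0,\qquad [D,E^s\cV]\subset E^{s-1}\cV.
\end{gathered}
\end{equation}

\section{Balancing the energy}\label{energy}

Along a particle of an Euler flow, the Bernoulli function $B=\frac12|u|^2+p$ changes at the rate $\partial_tp$. For our vortex this asks for a solution of $DB=\psi$. The swirl has energy $\Gamma^2/x$, so we need $B-p_0-\Gamma^2/x$ to be positive.

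We first examine this in the \emph{model}, obtained by replacing every object by its leading part. Equivalently, we take $\sigma=\zeta$ and $V=V^0$ in Section \ref{vortex}, and let $(\eps,\zeta)$ range over the closed quadrant minus the origin. Everything in the model is homogeneous in $(\eps,\zeta)$. There $\bT Y=1$ and $DY=0$. So in the coordinates $(\eps,\Gamma,Y)$, which are valid on the dense set $\Gamma>0$, we have $D=\partial_\eps$ and $\bL=Y\partial_Y$. Moreover $V_\eps/V_\zeta=kw/(1+kw)$. Thus in the model
\begin{equation}\label{model}
[D,\bL]=0,\qquad \dv\bL=1,\qquad \psi=E^{-k}(\Xi_k+\chi^2).
\end{equation}
Since $D\zeta=O(w)$, the flow $\Phi_s$ of $D$ is defined and smooth for all $s\ge0$. It follows particles into the past.

\begin{lemma}[Energy gain]\label{gain}
In the model, with $o(1)$ tending uniformly to zero as $n\to\infty$, we have
\begin{align*}
-p_0-\frac{\Gamma^2}x&=\big(\tfrac34+o(1)\big)nE^{-\kappa},\\
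\int_0^\infty\psi\circ\Phi_s\,ds&\le\big(\tfrac58+o(1)\big)nE^{-\kappa}.
\end{align*}
\end{lemma}

\begin{proof}
The first claim follows from \eqref{omega}, \eqref{avg} and $\Gamma^2/x=w\chi^2E^{-\kappa}$. For the second, by Fatou's lemma we may assume $\Gamma>0$. Then $W$ stays finite along the trajectory, and
$$DW=\frac1{V^0_\sigma(\eps,\zeta)}\int_W^2V^0_{\sigma\eps}\big(\eps,\Gamma(1+s^2)\big)\,ds.$$
The function $V^0_{\sigma\eps}=n(n+1)\sigma^{n-1}(\eps+\sigma)^{n-1}(\eps+2\sigma)$ increases with $\sigma$. At $\sigma=\zeta$ it satisfies $n\le EV^0_{\sigma\eps}/V^0_\sigma\le n+1$.

When $|W|\ge2$, this gives
$$|D\zeta|=2\Gamma|W||DW|\le4(n+1)\Gamma W^2/E\le4(n+1).$$
Hence $\max(\zeta,5\Gamma)$, which lies between $\zeta$ and $5\zeta$, changes at rate at most $4(n+1)$. It follows that $\zeta\le5\zeta\circ\Phi_s+4(n+1)s$. Since $\eps\circ\Phi_s=\eps+s$, we get
$$E\circ\Phi_s\ge\max\big(s,E/(8n)\big),$$
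and therefore
$$\int_0^\infty(E\circ\Phi_s)^{-k}\,ds\le(n+1)(8n)^{1/n}E^{-\kappa}=(1+o(1))nE^{-\kappa}.$$

When $|W|\ge1$ we have $\Xi_k+\chi^2\le\frac38+\frac14+o(1)$, so these times contribute at most the stated amount. When $|W|\le1$, we keep only the integral over $[1,2]$ in the formula for $DW$ and find $DW\ge n/E$. The trajectory thus crosses this region at most once, and $\int ds/(E\circ\Phi_s)\le2/n$ during the crossing. The crossing contributes only $O(E^{-\kappa}/n)$.
\end{proof}

We now fix $n$ so large that both $o(1)$ terms are at most $1/100$ in magnitude, and we fix $\omega$. Constants may depend on these from here on. The natural solution $-\int_0^\infty\psi\circ\Phi_s\,ds$ of $DB=\psi$ leaves a positive amount of energy, but it has no reason to be algebraic. We can make it so if we admit a small flux $\bJ$ along the level sets of $\Gamma$.

\begin{proposition}\label{flux}
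Let $\delta>0$. If $\eps_0$ is small enough, there exist $B_0\in E^{-\kappa}\cR_0$ and $\bJ\in E^{-k}\cV$ such that
\begin{equation}\label{mean}
DB_0+\dv\bJ=\psi,
\end{equation}
the leading part of $B_0$ is at least $-\frac23nE^{-\kappa}$, and
\begin{equation}\label{small}
|\dv\bJ|+E^{-1}|\bJ E|+E^\kappa|\bJ B_0|\le\delta E^{-k}.
\end{equation}
\end{proposition}

\begin{proof}
We begin with exact solutions of \eqref{mean}. By \eqref{psi}, $V_\zeta\psi$ is a finite sum of terms $\zeta^iE^{j-\kappa}$ times trigonometric polynomials in $\eta$, where $i,j$ are integers with $i\ge n-1$ and $i+j\ge2n-1$. Since $\kappa\notin\Z$, each term can be integrated in $\eps$ without a logarithm. By \eqref{mono}, this produces $B_1\in E^{-\kappa}\cR_0$ with $\partial_\eps(V_\zeta B_1)=V_\zeta\psi$. By \eqref{incomp}, this means that $DB_1-\dv(B_1\bv)=\psi$. As $D$ preserves volume, we have $D\dv\bZ=\dv[D,\bZ]$ for every $\bZ\in E^{-\kappa}\cV$. Hence
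\begin{equation}\label{family}
B_0=B_1+\dv\bZ,\qquad \bJ=-B_1\bv-[D,\bZ]
\end{equation}
solve \eqref{mean}. They lie in the required spaces by \eqref{classes}.

We next choose $\bZ$ in the model. There $-B_1\bv=f\bL$, where $f=B_1Y_\eps/Y$ belongs to $E^{-k}\cR_0$ by \eqref{Yform}. For $\bZ=Z\bL$, the identities \eqref{model} give
$$(1+\bL)f=\psi-DB_1,\qquad B_0=B_1+(1+\bL)Z,\qquad \bJ=e\bL,$$
with $e=f-DZ$. For a large parameter $R$, take
$$Z=-\int_0^{RE}f\circ\Phi_s\,ds,$$
which is smooth and homogeneous of degree $-\kappa$. Write $h^*=h\circ\Phi_{RE}$ for any function $h$. Since $\bL$ and $D$ commute with $\Phi_s$, we compute
$$e=(1+R\,DE)f^*,\qquad B_0=-\int_0^{RE}\psi\circ\Phi_s\,ds+B_1^*-R(\bL E)f^*.$$
We have $\bL(h^*)=(\bL h)^*+R(\bL E)(Dh)^*$ and $E^*\ge RE$. So if $h$ is smooth and homogeneous of degree $-j<0$, then $h^*$ and $\bL(h^*)$ are $O((RE)^{-j})$. Using also the bound on $\int(E\circ\Phi_s)^{-k}ds$ from the proof of Lemma \ref{gain}, we obtain, uniformly in $R\ge1$,
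\begin{gather*}
|e|+|\bL e|=O(R^{-\kappa}E^{-k}),\qquad \bL B_0=O(E^{-\kappa}),\\
B_0\ge-\big(0.64\,n+O(R^{-\kappa})\big)E^{-\kappa}.
\end{gather*}
Given $\delta'>0$, take $R$ large. Then approximate $E^\kappa Z$ in $C^2([0,1]\times\R/2\pi\Z)$ by a polynomial in $w,\cos\eta,\sin\eta$. This yields homogeneous $Z\in E^{-\kappa}\cR_0$ and $e\in E^{-k}\cR_0$ for which, in the model,
\begin{equation}\label{modelbounds}
|e|+|\bL e|\le\delta'E^{-k},\qquad |\bL B_0|\le CE^{-\kappa},\qquad B_0\ge-\tfrac23nE^{-\kappa},
\end{equation}
with $C$ independent of $\delta'$.

Finally we return to $\Omega$, keeping these functions $Z$ and $e$. Let $(B_2,\bJ_2)$ be given by \eqref{family} with $\bZ=Z\bL$. For a large integer $j$, the field $\bJ'=\bJ_2-(1-\zeta)^je\bL$ has vanishing leading part, so it lies in $E^{-\kappa}\cV$. Our final choice is $\bZ=Z\bL+\eps\bJ'$, which gives
$$B_0=B_2+\eps\dv\bJ',\qquad \bJ=(1-\zeta)^je\bL-\eps[D,\bJ'].$$
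The leading part of $B_0$ is the one in \eqref{modelbounds}. Note that $\bL\big((1-\zeta)^j\big)=O(j\zeta(1-\zeta)^j)$ is bounded uniformly in $j$. Comparing $\bL e$ and $\bL B_2$ with their leading parts, and using \eqref{classes}, we see that $E^k$ times the left side of \eqref{small} is at most
$$C\delta'+C_ZE(1-\zeta)^j+C_{Z,j}\,\eps\le C\delta'+C_Z(\eps_0+1/j)+C_{Z,j}\,\eps_0.$$
We choose $\delta'$ small, then $j$ large, and then $\eps_0$ small.
\end{proof}

To remove the flux we add a sphere $S^2$, over which particles of different energies move at different speeds. We also let the pressure vary over the sphere. It will be $a(\theta)p_0$, where
$$a(\theta)=1+\frac{\theta_1+\theta_2\theta_3}{100},\qquad\theta\in S^2.$$
We use a rotated coordinate $\vartheta\in S^2$, with $\theta=O\vartheta$ for a map $O:\Omega\to\mathrm{SO}(3)$. Call a function on $\Omega\times S^2$ \emph{admissible} if it is obtained from $\cR_0$, the coordinates of $\vartheta$, and positive roots of strictly positive elements of $\cR_0$, by ring operations and division by nowhere vanishing functions.

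\begin{proposition}\label{exact}
For small enough $\eps_0$ there exist an admissible map $O$, a function $B$ with $E^\kappa B$ admissible, and a vector field $\tilde D$ on $(\Omega\cap\{E>0\})\times S^2$ with the following properties.
\begin{itemize}
\item[(i)] $E(\tilde D-\partial_\eps)$ is a combination, with admissible coefficients, of $\zeta(1-\zeta)\partial_\zeta$, $\partial_\eta$, and polynomial vector fields on $S^2$.
\item[(ii)] $\tilde D$ preserves $V_\zeta\,d\eps\,d\zeta\,d\eta\,d\vartheta$, and
$$\tilde D\Gamma=0,\qquad \tilde DB=a(O\vartheta)\psi.$$
\item[(iii)] $E^\kappa\big(B-a(O\vartheta)(p_0+\Gamma^2/x)\big)$ is strictly positive on $\{E=0\}$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $A=c_0E^{-\kappa}$ with $0<c_0\le1$, and take $B_0,\bJ$ from Proposition \ref{flux}. Put $\bw=3\bJ/A\in E^{-1}\cV$ and $h=\vartheta_3$, and set
$$B=B_0+Ah,\qquad \tilde D=D+h\bw+\tfrac12(\dv\bw)\nabla_{S^2}h+\vartheta\times\nabla_\vartheta\Psi,$$
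where $\Psi$ is a polynomial in $\vartheta$ to be chosen. The last field is divergence-free on $S^2$, and $\Delta_{S^2}h=-2h$. Hence $\tilde D$ preserves the volume, and it annihilates $\Gamma$.

From \eqref{mean} and $|\nabla_{S^2}h|^2=1-h^2$ we compute
\begin{equation}\label{DB}
\tilde DB=\psi+c_1h+c_2\frac{3h^2-1}2+A(\vartheta_1\partial_{\vartheta_2}-\vartheta_2\partial_{\vartheta_1})\Psi,
\end{equation}
where $c_1=DA+\bw B_0$ and $c_2=\bw A-\dv\bJ$. By \eqref{small}, both coefficients are $O(c_0+\delta/c_0)E^{-k}$. Recall that $E^k\psi$ is bounded below. Choosing $c_0$ small and then $\delta$ small, we make the functions $\gamma_i=100c_i/\psi\in\cR_0$ at most $1/4$ in magnitude.

Define a unit vector $o$ by
$$o_1=\gamma_1,\qquad o_3\pm o_2=\sqrt{1-\gamma_1^2\pm2\gamma_2},$$
so that $o_2o_3=\gamma_2$ and $o_3>0$. Let $O$ be the rotation by $\pi$ about $o+(0,0,1)$. It is admissible, and it maps $(0,0,1)$ to $o$.

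The mean of a spherical harmonic over a circle $\{\theta\cdot o=h\}$ is its value at $o$ times the Legendre polynomial of the same degree evaluated at $h$. The functions $\theta_1$ and $\theta_2\theta_3$ are harmonics of degrees one and two. Therefore
$$(a(O\vartheta)-1)\psi-c_1h-c_2\frac{3h^2-1}2$$
has mean zero on each circle on which $h$ is constant. The operator $\vartheta_1\partial_{\vartheta_2}-\vartheta_2\partial_{\vartheta_1}$ is invertible on the polynomials of degree at most two on $S^2$ with this property. So we can choose $\Psi$, with $E\Psi$ admissible, to make the right side of \eqref{DB} equal to $a(O\vartheta)\psi$. This gives (i) and (ii).

By Lemma \ref{gain} and Proposition \ref{flux}, the function in (iii) is at least $-\frac23n-1+0.98\cdot0.74\,n$ on $\{E=0\}$. This is positive since $n$ is large.
\end{proof}

By compactness, after adding a large constant to $B$ we may assume that the function in (iii) is strictly positive on all of $\Omega\times S^2$. We do so; the identities in (ii) are unaffected.

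\section{Blowup}\label{final}

We can now prove Theorem \ref{main}. We place the vortex on a compact manifold $N$, describe its state space $\Sigma$, and check the hypotheses of Proposition \ref{realise}.

Let $N=S^{2n+1}\times S^1\times S^2$. Write its points as $(\bx_1,\bx_2,y,\theta)$ with $(\bx_1,\bx_2)\in\C^n\times\C$, and put $x=|\bx_1|^2$. Give $N$ the metric
$$\frac1{2a(\theta)}\,g_{S^{2n+1}}+a(\theta)^{2n+1}dy^2+g_{S^2}.$$
Its volume form is a constant multiple of the standard one. In the variables $x,y,\theta$ it is thus proportional to $d(x^n)\,dy\,d\theta=V_\zeta\,d\zeta\,d\eta\,d\vartheta$.

For a small $\delta_*>0$ with $\delta_*^{2n}\le\eps_0$, set
$$\eps=(\delta_*\sin t)^{2n},\qquad -\pi/2\le t<0.$$
Let $u_N$ be the velocity field which moves $(\eps,\zeta,\eta,\vartheta)$, and hence $(x,y,\theta)$, according to $\dot\eps\tilde D$, which keeps $\bx_2/|\bx_2|$ fixed, and which rotates $\bx_1/|\bx_1|$ by complex multiplication with angular velocity $2a\Gamma/x$. The field $x(1-x)\partial_x$ is analytic on the sphere, being a quarter of the gradient of $x$. So by Proposition \ref{exact} and \eqref{xform}, $u_N$ is analytic and divergence-free. The pressure is $p=a(\theta)p_0$.

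The space $\Sigma$ has coordinates $\cos t,r,\tau\in\R$, $b_1\in\C^n$, $b_2\in\C$, $e^{i\eta},e^{i\varphi}\in S^1$ and $\vartheta\in S^2$, subject to
$$\tau^{2n}+|b_1|^2=1,\qquad r^{2n}|b_1|^2+|b_2|^2=1,\qquad \cos^2t+(r\tau/\delta_*)^2=1.$$
We put $\sin t=r\tau/\delta_*$, $E=r^{2n}$ and $w=|b_1|^2$. This maps $\Sigma$ to $\Omega\times S^2$, consistently with the formula for $\eps$, and shows that $\Sigma$ is compact. At $r=0$ the equations have independent differentials and $\partial_r$ is tangent to $\Sigma$. For $r\ne0$, independence is seen by passing to the variables $r\tau$ and $r^nb_1$. For each of the finitely many roots $f^{1/j}$ that we have used, including $\nu^{1/n}$, we add a coordinate $s$ with $s^{2j}=f$, so that $f^{1/j}=s^2$. The result, still called $\Sigma$, is an algebraic manifold. All our admissible functions belong to its ring $\cR$, and $E^\kappa=r^2$.

Let $D_t$ be the vector field with $D_tt=1$ that acts as $\dot\eps\tilde D$ on $(\eps,\zeta,\eta,\vartheta)$, keeps the directions of $b_1,b_2$ fixed, and annihilates the angle $\varphi_0=\varphi-\omega\log E$. We have
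\begin{equation}\label{rate}
\dot\eps/E=2n\delta_*\tau^{2n-1}r^{-1}\cos t.
\end{equation}
By Proposition \ref{exact}(i), the derivatives along $D_t$ of $\log\zeta$, $\log(1-\zeta)$, $\log E$, $\eta$, $\varphi$, and of all our admissible functions, therefore lie in $r^{-1}\cR$. In particular $D_tr\in\cR$. Also
\begin{gather*}
D_t\tau=\frac{\delta_*\cos t-\tau D_tr}r,\\
D_tb_1=\frac{b_1}2D_t\log\frac\zeta E,\qquad D_tb_2=\frac{b_2}2D_t\log(1-\zeta).
\end{gather*}
Hence $D_t\cR\subset r^{-1}\cR$. On $\Sigma$ we define $y=\eta+\varphi$, which agrees with the earlier definition when $\varphi_0=0$. We then set
$$X=(x,\cos y,\sin y,\theta)\in\cR,\qquad q=(q_0,q_1,q_2,q_3)=\Big(\frac1r,\ \frac\Gamma{r^{2n+1}},\ \frac{e^{i\varphi}}r,\ 1\Big).$$
Then $|X|\le2$, $q\in r^{-1}\cR$, and $D_tq=-\frac{D_tr}r\Theta q$.

We next compute the force, writing a dot for $D_t$. By \eqref{mono} and \eqref{xform}, the quotients $x/(\zeta E^k)$ and $(1-x)/(1-\zeta)$ are invertible in $\cR$. So $\dot x=x(1-x)\varrho$ with $\varrho\in r^{-1}\cR$. The kinetic energy $\frac12|u_N|^2$ equals $\cT+U$, where
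$$\cT=\frac{x(1-x)\varrho^2}{16a}+\frac{a^{2n+1}\dot y^2}2+\frac{|\dot\theta|^2}2,\qquad U=\frac{a\Gamma^2}x.$$
Both lie in $r^{-2}\cR$. The momentum associated with $\cT$ is the one-form
$$\xi=\frac\varrho{8a}\,dx+a^{2n+1}\dot y\,dy+\dot\theta\cdot d\theta.$$
Its Euler--Lagrange expression $\cA=\mathcal L_{D_t}\xi-d\cT=\iota_{D_t}d\xi+d\cT$ is
$$\cA=\Big(D_t\frac\varrho{8a}+\frac{(1-2x)\varrho^2}{16a}\Big)dx+D_t(a^{2n+1}\dot y)\,dy+\ddot\theta\cdot d\theta-\frac{\partial\cT}{\partial a}\,da.$$

Let $d'$ be the differential in $(x,y,\theta)$ alone. In applying it we regard $U$ as a function of $(x,\theta,\Gamma)$, and $p$ as a function of $(t,x,y-\varphi_0,\theta)$. The direction of $\bx_1$ moves along a great circle, and its angular momentum $\Gamma$ is conserved. The acceleration of a trajectory of $u_N$ is therefore the covector $\cA+d'U$. The force we need is
\begin{equation}\label{force}
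\begin{split}
F\cdot dX&=\cA+d'U+d'p\\
&=\cA+a\Big(\partial_xp_0-\frac{\Gamma^2}{x^2}\Big)dx+a\,\partial_\eta p_0\,dy+\Big(p_0+\frac{\Gamma^2}x\Big)da,
\end{split}
\end{equation}
where $\partial_x$ is taken at fixed $\eps$ and $y$. By \eqref{xform}, we have $x_\zeta\in E^k(1+kw)(1+E^3\cR)$. Together with \eqref{pder}, this shows that $\partial_xp_0$ and $\Gamma^2/x^2$ both belong to $\chi^2E^{-2k}(1+E^3\cR)$. Their difference thus lies in $E^{3-2k}\cR=r^{2n-4}\cR\subset\cR$. All the other coefficients in \eqref{force} lie in $r^{-2}\cR$, so we may take $F\in r^{-2}\cR$.

Now define
$$K=B-p-U-\cT\in r^{-2}\cR,\qquad \lambda=B\,dt-\xi.$$
Since $dt=\cos t\,d\sin t-\sin t\,d\cos t$ and $\sin t\in r\cR$, the form $\lambda$ is of the type allowed in Proposition \ref{realise}. We arranged that $r^2(B-p-U)$ has a positive lower bound, which does not depend on $\delta_*$. By \eqref{rate}, $r^2\cT=O(\delta_*^2)$. So hypothesis (i) holds once $\delta_*$ is small.

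By Proposition \ref{exact}(ii) we have $D_tB=\dot\eps a\psi$, and hence
\begin{align*}
\iota_{D_t}d\lambda&=\dot\eps a\psi\,dt-dB-\cA+d\cT,\\
dp&=d'p+\dot\eps a\psi\,dt-a\,\partial_\eta p_0\,d\varphi_0,\\
dU&=d'U+\frac{2a\Gamma}x\,d\Gamma.
\end{align*}
Combining these with \eqref{force} gives
$$dK+F\cdot dX+\iota_{D_t}d\lambda=a\,\partial_\eta p_0\,d\varphi_0-\frac{2a\Gamma}x\,d\Gamma.$$
Both $\varphi_0=\arg q_2+2n\omega\log|q_0|$ and $\Gamma=q_1q_0^{-2n-1}$ are functions of $q$ that are invariant under $e^{s\Theta}$. The right side is therefore $\beta\cdot dq$, where
$$\beta=a\,\partial_\eta p_0\,\nabla_q\varphi_0-\frac{2a\Gamma}x\nabla_q\Gamma,\qquad\beta\cdot\Theta q=0.$$
We have $\partial_\eta p_0\in r^{-2}\cR$ and $\nabla_q\varphi_0\in r\cR$, while $\Gamma/x\in r^{-2n-2}\cR$ and $\nabla_q\Gamma\in r^{2n+1}\cR$. Thus $\beta\in r^{-1}\cR$. Hypotheses (ii) and (iii) hold, and Proposition \ref{realise} supplies $H$ and $\mu$.

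At time $t=-\pi/2$, lift each point of $N$ to $\Sigma$ by taking $r=E^{1/2n}$, $\tau=-\delta_*/r$, $\varphi_0=0$, positive values for the root coordinates, and
$$b_1=r^{-n}\sqrt{\frac\zeta x}\,\bx_1,\qquad b_2=\sqrt{\frac{1-\zeta}{1-x}}\,\bx_2.$$
This lift is analytic. Let it evolve by $D_t$. Since $r\ge\delta_*|\sin t|$, it remains in $\{r>0\}$ for $t<0$, and its coordinates $x,y,\theta$ are those of the corresponding trajectory of $u_N$. Composing with the inverse of the flow of $u_N$, we obtain $\mu$ as an analytic function on $[-\pi/2,0)\times N$. We regard $H$ as a function on $N\times\mathfrak g^*$ through $X$. Then \eqref{goal} and \eqref{force} are exactly the equations \eqref{newton}.

Proposition \ref{lift} now gives a compact analytic Riemannian manifold $(M,g)$, and an analytic Euler flow on $[-\pi/2,0)\times M$, with
$$\tfrac12|u|_g^2=\cT+U+K\asymp r^{-2}.$$
Let $S=\{\bx_1=0\}\subset M$. It has codimension $2n$, and $\dist(\cdot,S)\asymp\sqrt x$. By \eqref{xform} we have $E\asymp\eps+x^{1/(1+k)}$, which says that
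$$r\asymp|t|+\dist(\cdot,S)^{\frac1{2n+1}}.$$
After a translation in time this is \eqref{profile}, with $T_*=\pi/2$. Finally, $u_N$, $p$, $D_t$ and the function $\mu$ on $\Sigma$ are analytic wherever $r>0$. A point of $M\setminus S$ has $r>0$ at $t=0$, and so does its whole backward trajectory. The same construction therefore defines the solution analytically near such a point. This completes the proof of Theorem \ref{main}. \qed

\end{document}
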